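\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\AA{\mathbb A}\def\CC{\mathbb C}\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\cF{\mathcal F}\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cO{\mathcal O}\def\cS{\mathcal S}
\def\fd{\mathfrak d}\def\ff{\mathfrak f}\def\fo{\mathfrak o}\def\fp{\mathfrak p}
\def\bm{\mathbf m}\def\bn{\mathbf n}\def\bu{\mathbf u}\def\bw{\mathbf w}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Sp{\mathrm{Sp}}\def\Sym{\mathrm{Sym}}\def\Mat{\mathrm M}
\def\tr{\mathrm{tr}}\def\diag{\mathrm{diag}}\def\ord{\operatorname{ord}}\def\trs{\,{}^t\!}
\def\mtrx#1#2#3#4{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

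\begin{document}
\title{Ikeda lifting of arbitrary cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Over any number field, we lift every cuspidal representation of half-integral weight that is orthogonal to the unary theta series to square-integrable automorphic forms of every degree, and we give all nonsingular Fourier coefficients of the lift. Neither holomorphy nor any restriction on ramification is needed. In particular, Ikeda's formula holds for Maass wave forms. We also determine when the lift is cuspidal.
\end{abstract}
\maketitle

\section*{\bf Introduction}

Ikeda \cite{Ik2} lifted elliptic eigenforms to Siegel cusp forms of even degree by writing down their Fourier expansions. Each coefficient is the product of a coefficient of a form of half-integral weight and of local Siegel series. The Jacobi forms of maximal index constructed by Yamana \cite{Y} have coefficients of the same shape, and Ikeda and Yamana \cite{IY} extended the lifting to holomorphic Hilbert cusp forms without supercuspidal components.

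Two difficulties arise for a general cusp form. At a supercuspidal place there is no Siegel series to start from. For a non-holomorphic form, isotropic matrices occur in the expansion, so that Fourier-Jacobi coefficients of singular index appear, and the expected series need not be automorphic. In this paper we overcome both.

Our result is as follows. Let $F$ be a number field and $G_m(\AA)$ the metaplectic cover of $\Sp_m(\AA)\subset\GL_{2m}(\AA)$. Let $\sigma$ be an irreducible genuine cuspidal representation of $G_1(\AA)$, orthogonal to the unary theta series. The Kirillov model of $\sigma_v$ consists of sections of a family of lines (or zero spaces) $\cL_t$, $t\in F_v^\times$. Let $\cH_m(\sigma_v)$ be the space of square-integrable sections
\[B\longmapsto\Phi(B)\in\cL_{\det B}\]
on the nonsingular symmetric matrices of size $m$. The $t$-th Fourier coefficient of $\sigma$ is a linear form $c_t$ on the tensor product of the local lines $\cL_t$.

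\begin{maintheorem}[cf. Theorems \ref{thm:31} and \ref{thm:32}]
For every $m\geq2$, each $\cH_m(\sigma_v)$ carries a canonical unitary representation of $G_m(F_v)$ of finite length, which is a degenerate principal series for almost all $v$. Their tensor product embeds in the discrete spectrum of $G_m(\AA)$ in such a way that the $B$-th Fourier coefficient of the image of $\Phi$ is
\[c_{\det B}(\Phi(B))\]
for every nonsingular $B$. An irreducible summand is cuspidal if and only if these coefficients vanish on it for all isotropic $B$.
\end{maintheorem}

For an even Hecke-Maass cusp form on $\SL_2(\ZZ)$, we obtain a square-integrable eigenform on $\Sp_{2n}(\ZZ)$ whose nonsingular coefficients are given by Ikeda's formula (Theorem \ref{thm:81}). It is not cuspidal when $n\geq2$. On the other hand, we obtain cusp forms of every degree as soon as $\sigma$ is holomorphic at a single real place, whatever its other components are. Odd Maass newforms of prime level give cusp forms of degrees three and four (Corollary \ref{cor:82}). We do not compute the singular coefficients of the non-cuspidal lifts.

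The case $m=2$ is the Saito-Kurokawa lifting of Piatetski-Shapiro \cite{PS}; see also \cite{DI}. For larger $m$, automorphic representations with these Satake parameters are provided by the classification of Arthur \cite{A} and its metaplectic analogue \cite{LW}, and in many cases by descent \cite{GRS} or by residues of Eisenstein series \cite{JLZ}. Obstructions to cuspidality over totally imaginary fields were found in \cite{JL}. Thus it is not their abstract existence that is new. Our contributions are the local model, the formula for the Fourier coefficients in full generality, and a construction that passes from degree one to degree $m$ without the trace formula or Eisenstein series.

The proof has two steps. Locally, the Siegel parabolic subgroup acts on $\cH_m$ geometrically, and two Jacobi groups act through the liftings of degrees one and two. A theorem of Tits glues these three actions, so that every degree follows from degree two (\S\ref{sec:4}, \S\ref{sec:5}). Such gluing was used for minimal representations in \cite{KS,T}. Globally, Ikeda's Fourier-Jacobi argument gives invariance under a congruence subgroup, provided that we fix a special vector at one auxiliary place. We extend by weak approximation, as in the converse theorem \cite{CP}, and remove the restriction by comparing two auxiliary places (\S\ref{sec:7}).

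\section*{\bf Notation}

We write $\Sym_m$ for the symmetric matrices of size $m$ and $\Sym_m^\times$ for the nonsingular ones. Put $B[A]=\trs ABA$. Unless it is said to be a number field, $F$ is a local field of characteristic zero with module $|\;|$ and a fixed nontrivial additive character $\psi$. The measure on $F$ is self-dual, and $\chi_d$ is the Hilbert symbol $(\,\cdot\,,d)$. If $F$ is nonarchimedean, then $\fo$, $\fp=(\varpi)$ and $q$ denote its integers, its maximal ideal and its residue cardinality. The space of smooth vectors of a unitary representation $\Pi$ is $\Pi^\infty$, and $\cS$ denotes a Schwartz-Bruhat space.

\section{\bf Preliminaries on Jacobi groups}\label{sec:1}

Let $G_m$ be the metaplectic double cover of $\Sp_m(F)$, which is split if $F=\CC$. Unipotent subgroups are identified with their canonical lifts. Put
\[\bm(A)=\mtrx A00{\trs A^{-1}},\qquad \bn(b)=\mtrx1b01,\]
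and let $\tilde A$ denote any element of $G_m$ over $\bm(A)$. These elements generate the inverse image $P_m$ of the Siegel parabolic subgroup.

Let $m=s+r$ with $s\geq1$. We embed $G_r$ in $G_m$ by means of the last $r$ coordinates. Let $R_r$ be the inverse image of the standard parabolic subgroup with Levi factor $\GL_s\times\Sp_r$, so that $R_0=P_m$. The inverse image of $\GL_s$ commutes with $G_r$, because $\Sp_r(F)$ is perfect. Put
\[\bu(x)=\bm\bigl(\mtrx{1_s}x0{1_r}\bigr),\qquad \bn(z,y,b)=\bn\bigl(\mtrx zy{\trs y}b\bigr).\]
The unipotent radical $U_r$ of $R_r$ is generated by the $\bu(x)$ and the $\bn(z,y,0)$.

For $S\in\Sym_s^\times$, the Weil representation $\omega_S$ of the Jacobi group $G_r\ltimes U_r$ on $L^2(\Mat_{s,r}(F))$ satisfies
\begin{equation}\label{11}
\begin{aligned}
\omega_S(\bn(z,y,b))\phi(x)&=\psi(\tr(Sz)+2\tr(\trs ySx)+\tr(S[x]b))\phi(x),\\
\omega_S(\bu(x'))\phi(x)&=\phi(x+x'),\\
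\omega_S(\tilde A)\phi(x)&=\gamma(\tilde A)^s\chi_{\det S}(\det A)|\det A|^{s/2}\phi(xA).
\end{aligned}
\end{equation}
Here $\gamma$ is the genuine character defined by the case $S=1$. It is compatible with block embeddings, and $\gamma(\tilde A)^2=\chi_{-1}(\det A)$. As representations of $G_r$, we have $\omega_{\diag[S,S']}=\omega_S\otimes\omega_{S'}$, and $\phi(x)\mapsto\phi(g^{-1}x)$ carries $\omega_{S[g]}$ to $\omega_S$. The subgroup $G_1$ acts only on the last column of $x$.

\begin{lemma}[Tits]\label{lem:11}
Let $m\geq3$. Homomorphisms from $R_0$, $R_1$, $R_2$ to a group which agree on the pairwise intersections extend to a homomorphism of $G_m$.
\end{lemma}

\begin{proof}
A group with a Tits system is the amalgam of its standard parabolic subgroups attached to sets of at most two simple roots \cite[II.1.7]{Se}. The group $G_m$ inherits a Tits system from $\Sp_m(F)$. Since $R_0$, $R_1$, $R_2$ omit three different simple roots, each such subgroup lies in one of them.
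\end{proof}

\section{\bf The representations of half-integral weight}\label{sec:2}

Let $\sigma$ be an infinite-dimensional irreducible genuine unitary representation of $G_1$. For $t\in F^\times$, the continuous linear forms on $\sigma^\infty$ which transform under $\bn(b)$ by $\psi(tb)$ form a space of dimension at most one \cite{GHP,W1}. Let $\cL_t=\cL_t(\sigma)$ be its dual, and let $f(t)\in\cL_t$ be the image of $f\in\sigma^\infty$. The operator
\[\tau(a)=\gamma(\tilde a)^{-1}\sigma(\tilde a)\qquad(a\in F^\times)\]
induces isomorphisms $\cL_{a^2t}\to\cL_t$, which we denote by the same symbol. We recall the Kirillov model.

\begin{lemma}\label{lem:21}
The spaces $\cL_t$ have norms, preserved by all $\tau(a)$, for which $f\mapsto(f(t))_t$ identifies $\sigma$ with the space of all sections that are square-integrable for $|t|^{-1}dt$.
\end{lemma}

\begin{proof}
No nonzero vector is fixed by $\bn(F)$. Hence Mackey's imprimitivity theorem realizes $\sigma|_{P_1}$ on the sections of a homogeneous Hilbert bundle over $F^\times$. Evaluation at $t$ is continuous on $\sigma^\infty$ and has dense image, so the fibre is a quotient of $\cL_t$. If the fibre is zero, then $\int\phi(b)\sigma(\bn(b))db=0$ for every $\phi\in\cS(F)$ whose Fourier transform is supported near $t$, and so $\cL_t=0$.
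\end{proof}

For $d\in F^\times$, the map $h\mapsto\diag[d,1]^{-1}h\,\diag[d,1]$ lifts uniquely to an automorphism $h\mapsto h^d$ of $G_1$. It sends $\bn(b)$ to $\bn(b/d)$ and multiplies $\tilde a$ by the sign $\chi_d(a)$. Put $\sigma^d(h)=\sigma(h^d)$. Then
\begin{equation}\label{21}
\cL_t(\sigma^d)=\cL_{dt}(\sigma),\qquad \tau_{\sigma^d}(a)=\chi_d(a)\tau(a).
\end{equation}
The operator $\tau(a)$ carries $\sigma^{a^2d}$ to $\sigma^d$, and $\phi(x)\mapsto\phi(dx)$ carries $\omega_1^d$ to $\omega_d$.

Let $\mu$ be a character of $F^\times$ with $|\mu|=|\;|^e$ and $|e|<\frac12$. We denote by $I_m(\mu)$ the space of smooth functions on $G_m$ such that
\[f(\bn(b)\tilde Ag)=\gamma(\tilde A)^m\mu(\det A)|\det A|^{(m+1)/2}f(g).\]
If $F$ is nonarchimedean, then $I_m(\mu)$ is irreducible, since reducibility requires $e\in\frac12+\ZZ$ (see \cite{KR} and \cite[\S7]{GI}). We call the data \emph{unramified} if $q$ is odd, $\psi$ has conductor $\fo$ and $\mu$ is unramified. In that case the cover splits over $\Sp_m(\fo)$, and $f_m^\circ\in I_m(\mu)$ denotes the spherical vector with $f^\circ_m(1)=1$.

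Now let $F$ be a number field and $\psi$ a nontrivial character of $\AA/F$. Let $\sigma=\otimes\sigma_v$ be an irreducible genuine cuspidal representation of $G_1(\AA)$ orthogonal to the unary theta series. By Waldspurger \cite{W1,W2}, there is a cuspidal representation $\pi$ of $\mathrm{PGL}_2(\AA)$ such that, for almost all $v$, we have $\sigma_v^\infty=I_1(\mu_v)$ and $\pi_v$ is induced from $(\mu_v,\mu_v^{-1})$. At these places $|e_v|\leq\frac14$ by \cite{GJ}. For $t\in F^\times$, let $\cL_t$ be the tensor product of the $\cL_t(\sigma_v)$, restricted with respect to the vectors $f_1^\circ(t)$. There is a unique linear form $c_t$ on $\cL_t$ such that
\[\int_{F\backslash\AA}f(\bn(b))\psi(-tb)db=c_t(\otimes_vf_v(t))\qquad(f=\otimes f_v\in\sigma^\infty).\]
As $\gamma$ is trivial on rational points,
\begin{equation}\label{22}
c_t\circ\tau(a)=c_{a^2t}\qquad(a\in F^\times).
\end{equation}

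\section{\bf Statement of the main theorems}\label{sec:3}

We begin with a local field. Let $\cH_m(\sigma)$ be the Hilbert space of sections $\Phi(B)\in\cL_{\det B}$ on $\Sym^\times_m$ which are square-integrable for the invariant measure $|\det B|^{-(m+1)/2}dB$. The group $P_m$ acts unitarily on it by
\begin{equation}\label{31}
\begin{aligned}
(\bn(b)\Phi)(B)&=\psi(\tr(Bb))\Phi(B),\\
(\tilde A\Phi)(B)&=\gamma(\tilde A)^m\tau(\det A)\Phi(B[A]).
\end{aligned}
\end{equation}
Thus $\cH_1(\sigma)=\sigma$. For $m=s+r$, $S\in\Sym_s^\times$ and $T\in\Sym_r^\times$, put
\begin{gather*}
B(S,x,T)=\begin{pmatrix}S&Sx\\ \trs xS&S[x]+T\end{pmatrix},\\
\Phi_S(x,T)=|\det T|^{-s/4}\Phi(B(S,x,T)).
\end{gather*}
We have $\det B(S,x,T)=\det S\det T$ and $dB=|\det S|^rdS\,dx\,dT$. By (\ref{21}), $\Phi_S$ lies in $L^2(\Mat_{s,r}(F))\otimes\cH_r(\sigma^{\det S})$ for almost all $S$, and
\[\|\Phi\|^2=\int\|\Phi_S\|^2|\det S|^{r-(m+1)/2}dS.\]

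\begin{theorem}\label{thm:31}
Let $\sigma$ be an infinite-dimensional irreducible genuine unitary representation of $G_1$, and let $m\geq2$.
\begin{enumerate}
\item There is a unique unitary representation $\Pi_m(\sigma)$ of $G_m$ on $\cH_m(\sigma)$ which extends {\rm(\ref{31})} and satisfies
\begin{equation}\label{32}
(h\Phi)_S=(\omega_S\otimes\sigma^{\det S})(h)\Phi_S\qquad(h\in G_1,\ S\in\Sym_{m-1}^\times).
\end{equation}
\item It is a finite direct sum of inequivalent irreducible representations. Its subrepresentations are the spaces of sections supported on a union $\cO$ of $\GL_m(F)$-orbits with the following property: for each $S\in\Sym^\times_{m-1}$, the set $\cO$ contains all or none of the matrices $\diag[S,t]$ with $\cL_{t\det S}\neq0$.
\item Suppose that $\sigma^\infty=I_1(\mu)$ with $|e|<\frac12$, and that $e=0$ if $F$ is archimedean. Then $\Pi_m(\sigma)^\infty\simeq I_m(\mu)$.
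\end{enumerate}
\end{theorem}

In the unramified case there is a unique spherical vector $\Phi^\circ$ such that $\Phi^\circ(B)=f_1^\circ(\det B)$ for all unimodular $B$ (Lemma \ref{lem:62}).

Let $F$ be a number field and $\sigma$ as at the end of \S\ref{sec:2}. Let $\Pi$ be the tensor product of the $\Pi_m(\sigma_v)$, restricted with respect to the $\Phi_v^\circ$. For $\Phi\in\Pi^\infty$ and $B\in\Sym^\times_m(F)$, the value $\Phi(B)$ is an element of $\cL_{\det B}$, and we put
\[W_B(\Phi)=c_{\det B}(\Phi(B)).\]

\begin{theorem}\label{thm:32}
Let $m\geq2$. There is an injective $G_m(\AA)$-equivariant map $\Phi\mapsto\cF_\Phi$ from $\Pi^\infty$ to the smooth functions on $\Sp_m(F)\backslash G_m(\AA)$ with the following properties.
\begin{enumerate}
\item For every $B\in\Sym_m^\times(F)$,
\[\int_{\Sym_m(F)\backslash\Sym_m(\AA)}\cF_\Phi(\bn(b)g)\psi(-\tr(Bb))db=W_B(g\Phi).\]
\item If $\Phi$ is finite under a maximal compact subgroup, then $\cF_\Phi$ is a square-integrable automorphic form.
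\item The image of an irreducible summand $\Pi'$ of $\Pi$ is cuspidal if and only if $W_B$ vanishes on $\Pi'^\infty$ for every $B$ that is isotropic over $F$. In that case $\cF_\Phi(g)=\sum_BW_B(g\Phi)$ for $\Phi\in\Pi'^\infty$.
\end{enumerate}
\end{theorem}

\section{\bf The space $\cH_2(\sigma)$}\label{sec:4}

We realize the local theta lift to $\mathrm{SO}_5$ on $\cH_2(\sigma)$. The inner product (\ref{41}) below is that of Li \cite{L}, and (\ref{42}) is a local form of the computation of Fourier coefficients in \cite{PS}.

Let $V$ be the space of triples $(u,B,y)\in F\times\Sym_2\times F$, with the quadratic form $uy-\det B$. We write $B=\mtrx azzc$. The group $\Sp_2(F)$ acts on $V$ on the right, through the Pl\"ucker coordinates $(\det C,D^\sharp C,\det D)$ of Lagrangian planes $(C\ D)$, where $\sharp$ denotes the adjugate. Explicitly, with $\delta=\det A$,
\begin{align*}
(u,B,y)\bn(b)&=(u,\ B+ub^\sharp,\ y+\tr(Bb)+u\det b),\\
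(u,B,y)\bm(A)&=(\delta u,\ \delta^{-1}B[A],\ \delta^{-1}y).
\end{align*}
An element $h$ of $\Sp_1(F)\subset\Sp_2(F)$ fixes $z$ and multiplies the rows $(u,a)$ and $(c,y)$ on the right. We write $\phi\mapsto g\phi$ for the resulting action of $\Sp_2(F)$ on $\cS(V)$. It commutes with the Weil representation $\omega$ of $G_1$ attached to $V$, for which $\omega(\tilde\delta)\phi(\xi)=\gamma(\tilde\delta)|\delta|^{5/2}\phi(\delta\xi)$.

For $X=\mtrx u{u'}a{a'}$, define $\hat\phi(X)\in\cS(F)$ by
\[\hat\phi(X)(z)=\iint\phi(u,B,y)\psi(u'y-a'c)\,dc\,dy.\]
In this mixed model,
\[(\omega(h)\phi)^\wedge(X)=\omega_1(h)\hat\phi(Xh),\qquad (h\phi)^\wedge(X)=\hat\phi(\trs hX).\]
For $f\in\sigma^\infty$ and $X\in\GL_2(F)$, put
\[\Psi(X)=\int_{\SL_2(F)}\omega_1(h)\hat\phi(Xh)\otimes\sigma(h)f\,dh.\]
The integrand decreases rapidly, also after evaluation at a point $(z,t)$. We have $\Psi(Xh^{-1})=(\omega_1\otimes\sigma)(h)\Psi(X)$. Put $X_a=\mtrx0{-1}a0$ and, for $a\det B\neq0$,
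\[J(\phi\otimes f)(B)=|a|\,|\det B|^{1/4}\,\Psi(X_a)(z,\det B).\]

\begin{lemma}\label{lem:41}
The map $J$ sends $\cS(V)\otimes\sigma^\infty$ onto a dense subspace of $\cH_2(\sigma)$. Up to a positive constant,
\begin{equation}\label{41}
\langle J(\phi\otimes f),J(\phi'\otimes f')\rangle=\int_{\SL_2(F)}\langle\omega(h)\phi,\phi'\rangle\langle\sigma(h)f,f'\rangle dh.
\end{equation}
\end{lemma}

\begin{proof}
Replacing the variable $c$ by $\det B$, we see that the left-hand side is $\int\langle\Psi(X_a),\Psi'(X_a)\rangle|a|\,da$. Under $X=X_ah'$, the measure $|a|\,da\,dh'$ is a multiple of $dX$. Hence this integral is a multiple of
\[\iint\langle\omega_1(h)\hat\phi(Xh),\hat\phi'(X)\rangle\langle\sigma(h)f,f'\rangle\,dX\,dh,\]
which is the right-hand side. To check absolute convergence, let $\diag[\lambda,\lambda^{-1}]$ with $|\lambda|\geq1$ be the Cartan component of $h$. The matrix coefficient of $\omega_1$ contributes $O(|\lambda|^{-1/2})$, the integral over $X$ contributes $O(|\lambda|^{-2})$, and the Haar measure is $O(|\lambda|^2)d^\times\lambda$.

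For the density, take $\hat\phi(X_ah)=\phi_1(a)\phi_2(h)\omega_1(h)^{-1}\phi_3$, with $\phi_1\in C_c^\infty(F^\times)$, $\phi_2\in C_c^\infty(G_1)$ genuine and $\phi_3\in\cS(F)$. Then $\Psi(X_a)$ is a multiple of $\phi_1(a)\phi_3\otimes\sigma(\phi_2)f$.
\end{proof}

\begin{proposition}\label{prop:42}
The representation $\Pi_2(\sigma)$ of Theorem \ref{thm:31} exists.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:41}, $J(\phi\otimes f)\mapsto J(g\phi\otimes f)$ defines a unitary representation of $\Sp_2(F)$ on $\cH_2(\sigma)$. Since $\trs hX_a=X_a(h^a)^{-1}$, the element $h\in\Sp_1(F)$ acts on $\Psi(X_a)$ by $(\omega_1^a\otimes\sigma^a)(h)$. This proves (\ref{32}), because
\[J(\phi\otimes f)_a(x,t)=|a|^{5/4}\Psi(X_a)(ax,at).\]

Put $\ell_B(\phi)=\int\phi(0,B,y)\psi(-y)dy$. Fourier inversion in $a'$ gives
\[|a|\int_F(\omega(\bn(x))\phi)^\wedge(X_a)(z)\,\psi(x\det B)\,dx=\ell_B(\phi).\]
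Integrating first over $\bn(F)$ in the definition of $\Psi$, we obtain
\begin{equation}\label{42}
J(\phi\otimes f)(B)=|\det B|^{1/4}\int\ell_B(\omega(h)\phi)\,(\sigma(h)f)(\det B)\,dh,
\end{equation}
where $h$ runs over $\bn(F)\backslash\SL_2(F)$. Now
\[\ell_B(\bn(b)\phi)=\psi(\tr(Bb))\ell_B(\phi),\]
\[\ell_B(\bm(A)\phi)=\gamma(\tilde\delta)|\delta|^{5/2}\ell_{B[A]}(\omega(\tilde\delta)^{-1}\phi).\]
Replacing $h$ by $\tilde\delta h$ in (\ref{42}) introduces the factor $|\delta|^{-2}\gamma(\tilde\delta)\tau(\delta)$. As $|\det B[A]|^{1/4}=|\delta|^{1/2}|\det B|^{1/4}$, we obtain (\ref{31}).
\end{proof}

\section{\bf Proof of Theorem \ref{thm:31} (1) and (2)}\label{sec:5}

The subgroups $P_m$ and $G_1$ generate $G_m$. This proves uniqueness. It also shows that an isomorphism $\sigma\simeq\sigma'$, applied to the values of sections, carries $\Pi_m(\sigma)$ to $\Pi_m(\sigma')$.

Let $m\geq3$, $r\in\{1,2\}$ and $s=m-r$. Put $\Pi_1(\sigma)=\sigma$. Using Proposition \ref{prop:42}, we let $G_r$ act on $\cH_m(\sigma)$ by
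\begin{equation}\label{51}
(h\Phi)_S=(\omega_S\otimes\Pi_r(\sigma^{\det S}))(h)\Phi_S\qquad(S\in\Sym_s^\times).
\end{equation}

\begin{lemma}\label{lem:51}
Formulas {\rm(\ref{31})} and {\rm(\ref{51})} define a representation of $R_r$ which agrees with {\rm(\ref{31})} on $R_r\cap P_m$.
\end{lemma}

\begin{proof}
By (\ref{31}), the group $U_r$ acts on $\Phi_S$ by $\omega_S\otimes1$. Clearly (\ref{31}) and (\ref{51}) agree on $\bn(0,0,b)$. For $A\in\GL_r(F)$, we have
\[B(S,x,T)[\diag[1_s,A]]=B(S,xA,T[A]).\]
Hence, with $\delta=\det A$, formula (\ref{31}) gives
\[(\tilde A\Phi)_S(x,T)=\gamma(\tilde A)^m|\delta|^{s/2}\tau(\delta)\Phi_S(xA,T[A]).\]
This agrees with (\ref{51}), because the signs $\chi_{\det S}(\delta)$ in (\ref{11}) and (\ref{21}) cancel. We thus have a representation of $G_r\ltimes U_r$ compatible with (\ref{31}).

An element over $g\in\GL_s(F)$ acts, up to the scalar $\gamma^m$, by
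\[\Phi_S(x,T)\longmapsto\tau(\det g)\Phi_{S[g]}(g^{-1}x,T).\]
The substitution carries $\omega_{S[g]}$ to $\omega_S$, and $\tau(\det g)$ carries $\sigma^{\det S[g]}$ to $\sigma^{\det S}$. So this operator commutes with (\ref{51}), as required.
\end{proof}

\begin{lemma}\label{lem:52}
The representations of $R_1$ and $R_2$ agree on $R_1\cap R_2$.
\end{lemma}

\begin{proof}
This group is generated by $G_1$ and a subgroup of $P_m$, so it suffices to consider $G_1$. Let $S\in\Sym_{m-2}^\times$. Put $g=\mtrx{1_{m-2}}{x_1}01$ and $S'=\diag[S,a][g]$. Then
\[B\bigl(S,(x_1,x_2),B(a,x_3,t)\bigr)=B(S',x',t),\qquad gx'=\left(\begin{smallmatrix}x_2\\x_3\end{smallmatrix}\right).\]
For fixed $S$, $x_1$ and $a$, the two normalizations of $\Phi$ differ by a constant. Through $R_2$, the group $G_1$ acts on the variables $(x_2,x_3,t)$ by $\omega_S\otimes\omega_a\otimes\sigma^{a\det S}$. In the variables $(x',t)$ this is $\omega_{S'}\otimes\sigma^{\det S'}$, which is its action through $R_1$.
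\end{proof}

Lemma \ref{lem:11} now gives an action of $G_m$ by unitary operators. It is strongly continuous on $P_m$, hence on the opposite unipotent radical, which is conjugate to $\bn(\Sym_m)$. It is therefore continuous near the identity. This proves (1).

An operator commuting with all $\bn(b)$ is multiplication by a function $\varphi(B)$, since $\dim\cL_t\leq1$. It commutes with $P_m$ exactly when $\varphi$ is constant on each of the finitely many $\GL_m(F)$-orbits. By (\ref{32}) and Schur's lemma, it then commutes with $G_1$ exactly when, for each $S$, the function $t\mapsto\varphi(\diag[S,t])$ is constant on the set where $\cL_{t\det S}\neq0$. This describes the commutant and proves (2).

\section{\bf Degenerate principal series}\label{sec:6}

Let $\sigma$ and $\mu$ be as in Theorem \ref{thm:31} (3). Let $\bw_m$ be a lift of $\mtrx0{-1_m}{1_m}0$. We arrange that $\bw_m=\bw'\bw_1$, where $\bw'$ lifts the corresponding element for the first $m-1$ coordinates. In the unramified case we take these lifts in $\Sp_m(\fo)$. For $f\in I_m(\mu)$ and $B\in\Sym_m^\times$, put
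\[w_B(f)=\int_{\Sym_m}f(\bw_m\bn(b))\psi(-\tr(Bb))db.\]
If $F$ is archimedean, this means the $L^2$ Fourier transform. Otherwise the integral stabilizes over large lattices, locally uniformly in $B$, and $w_B$ spans the space of linear forms which transform under $\bn(b)$ by $\psi(\tr(Bb))$ \cite{Ka}. Both facts hold for the cover as well, since they only use that the smaller Bruhat cells support no nonsingular character.

We identify $\cL_t$ with $\CC$ by $f(t)=|t|^{1/2}w_t(f)$. Then $\tau(a)=\mu(a)^{-1}$. Put
\[\Phi_f(B)=|\det B|^{(m+1)/4}w_B(f).\]

\begin{proposition}\label{prop:61}
The map $f\mapsto\Phi_f$ is an isomorphism of $I_m(\mu)$ onto $\Pi_m(\sigma)^\infty$.
\end{proposition}

\begin{proof}
A change of variables gives (\ref{31}). To check (\ref{32}), we follow \cite{Ik1}. If $F$ is archimedean, we restrict to the dense $R_1$-stable space of functions supported in the open set $P_m\bw'R_1$. Fix $S\in\Sym_{m-1}^\times$, and put $d=\det S$ and
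\[\beta(f)(x)=\int f(\bw'\bn(z,0,0)\bu(x))\psi(-\tr(Sz))dz.\]
The map $\beta$ is $U_1$-equivariant for $\omega_S$ and takes values in $\cS(F^{m-1})$. For $p=\bn(b)\tilde a\in P_1$, comparison with (\ref{11}) gives
\[\beta(pf)=\gamma(\tilde a)\mu(a)\chi_d(a)|a|\,\omega_S(p)\beta(f).\]
Therefore $\xi_f(h)=\omega_S(h)^{-1}\beta(hf)$ defines a $G_1$-equivariant map to $\omega_S\otimes I_1(\mu\chi_d)$.

Since $\omega_S(\bw_1)$ is a multiple of a Fourier transform, there is a constant $C_S\neq0$ such that $\xi_f(\bw_1\bn(b))(x)$ equals
\[C_S\iint f(\bw_m\bn(z,y,b))\psi(-\tr(Sz)-2\trs ySx-bS[x])\,dz\,dy.\]
Taking the Fourier transform in $b$, we obtain
\begin{equation}\label{61}
w_t(\xi_f(\,\cdot\,)(x))=C_S\,w_{B(S,x,t)}(f).
\end{equation}
In the nonarchimedean case it is enough to make this computation for $f$ supported in the big cell, by the uniqueness of $w_B$.

The map which sends $f_1\in I_1(\mu)$ to $h\mapsto f_1(h^d)$ identifies $(\sigma^d)^\infty$ with $I_1(\mu\chi_d)$. It pulls $w_t$ back to a constant multiple of $w_{dt}$. Hence (\ref{61}) says that $(\Phi_f)_S$ is a fixed multiple of $\xi_f$, which proves (\ref{32}).

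If $F$ is archimedean, Plancherel's theorem completes the proof. Otherwise, the $f$ for which $\Phi_f$ is square-integrable form a subspace stable under $P_m$ and $G_1$. Every locally constant section with compact support in $\Sym_m^\times$ comes from such an $f$, supported in the big cell. By irreducibility, $I_m(\mu)$ embeds densely in $\Pi_m(\sigma)$. Being admissible, it is the whole space of smooth vectors.
\end{proof}

This completes the proof of Theorem \ref{thm:31}. We next record an estimate in the unramified case. If $\ord t$ is $0$ or $1$, then $w_t(f_1^\circ)$ is $1+\chi_t\mu(\varpi)q^{-1/2}$ or $1-\mu(\varpi)^2q^{-1}$ respectively. We may therefore define a norm $\|\;\|_0$ on $\cL_t$ by requiring that
\[\|(\tau(a)f_1^\circ)(t)\|_0=1\quad\text{whenever }\ord(a^2t)\in\{0,1\}.\]

\begin{lemma}\label{lem:62}
Suppose that the data are unramified and $|e|\leq\frac14$. There is a multiple $\Phi^\circ$ of $\Phi_{f_m^\circ}$ with the following properties.
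\begin{enumerate}
\item $\Phi^\circ_S=\mathbf 1_{\fo^{m-1}}\otimes f_1^\circ$ for unimodular $S$, and $\Phi^\circ(B)=f_1^\circ(\det B)$ for unimodular $B$.
\item $\Phi^\circ$ is supported in $\Sym_m(\fo)$, and $\|\Phi^\circ(B)\|_0\leq|\det B|^{-C}$ with $C$ depending only on $m$.
\end{enumerate}
Assertion {\rm(1)} holds whenever $|e|<\frac12$.
\end{lemma}

\begin{proof}
For unimodular $S$, invariance under the integral Jacobi group gives $(\Phi_{f^\circ_m})_S=\kappa(S)\mathbf 1_{\fo^{m-1}}\otimes f_1^\circ$. Any two unimodular matrices $S$ occur as upper left blocks of $\GL_m(\fo)$-equivalent unimodular matrices. So $\kappa(S)=\kappa$ is independent of $S$. For unimodular $B$, the Siegel series $w_B(f_m^\circ)$ is a product of at most $m+1$ factors of the form $1\pm\mu(\varpi)q^{-j/2}$ or $1-\mu(\varpi)^2q^{-j}$ with $j\geq1$ \cite[\S16]{Sh2}. Hence $\kappa\neq0$, and $|\kappa|\geq q^{-C}$ if $|e|\leq\frac14$. This proves (1).

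The assertion on the support follows from invariance under $\bn(\Sym_m(\fo))$. Let $B$ be integral, and put $k=\ord\det B+1$. If $Y\in\Sym_m(\fp^k)$, then $B+Y=B[A]$ with $A=(1+B^{-1}Y)^{1/2}\in\GL_m(\fo)$. So $w_{B+Y}(f_m^\circ)=w_B(f_m^\circ)$. Averaging over $Y$ restricts the defining integral to $\Sym_m(\fp^{-k})$. The integrand has absolute value at most one, so $|w_B(f_m^\circ)|\leq q^{km(m+1)/2}$. This proves (2) for $k\geq2$, and the case $k=1$ follows from (1).
\end{proof}

\section{\bf Proof of Theorem \ref{thm:32}}\label{sec:7}

From now on $F$ is a number field. Let $\Sigma$ be a finite set of places, containing the archimedean ones, outside which Lemma \ref{lem:62} applies. The archimedean places are treated together.

We first make a local remark. The restrictions of $\Pi_m(\sigma_v)$ to $P_m$ and to $R_1$ are finite sums of representations induced from stabilizers of matrices $B$ and $S$ respectively. Smooth vectors of an induced representation are smooth functions with values in smooth vectors; for Lie groups see \cite{Po}. Hence $\Phi(B)$ and $\Phi_S$ are defined for every $B$ and $S$, and depend continuously on a smooth vector $\Phi$. Moreover, (\ref{32}) holds for every $S$. Being smooth under the Jacobi group, $\Phi_S$ is a Schwartz function of $x$ with values in $\sigma_v^\infty$.

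\begin{lemma}\label{lem:71}
The series $\Lambda(\Phi)=\sum_{B\in\Sym_m^\times(F)}W_B(\Phi)$ converges absolutely. It defines a linear form on $\Pi^\infty$ which is continuous in the archimedean variable and invariant under $P_m(F)$.
\end{lemma}

\begin{proof}
Let $\Phi=\otimes\Phi_v$, and enlarge $\Sigma$ so that $\Phi_v=\Phi_v^\circ$ outside $\Sigma$. We use the norms of Lemma \ref{lem:21} in $\Sigma$ and $\|\;\|_0$ elsewhere. There are finitely many cusp forms in $\sigma$ such that each nonzero $\cL_t$ contains a unit vector which is the value at $t$ of a translate of one of them. Since cusp forms are bounded, the norms of the $c_t$ are bounded.

At the places in $\Sigma$, write $B=B_0[A]$, where $B_0$ lies in a finite set and $A^{\pm1}$ is polynomially bounded in terms of $B^{\pm1}$. Then $\|\Phi_v(B)\|=\|(\tilde A\Phi_v)(B_0)\|$ is also polynomially bounded. Indeed, evaluation at $B_0$ is bounded by a Sobolev norm in the archimedean case, and by the $L^2$-norm times a power of the level otherwise. Applying the Lie algebra of $\bn(\Sym_m(F_\infty))$, we gain any negative power of the archimedean size of $B$.

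Only the $B$ in a lattice contribute. For these, all $|\det B|_v^{-1}$, as well as their product over the finite places, are polynomially bounded in the size of $B$, by the product formula. Together with Lemma \ref{lem:62}, this proves convergence and continuity. The invariance follows from (\ref{31}) and (\ref{22}).
\end{proof}

\begin{lemma}\label{lem:72}
For $S\in\Sym_{m-1}^\times(F)$, let $\Lambda_S$ be the part of $\Lambda$ over the matrices with upper left block $S$. Then $\Lambda_S$ is invariant under $\Sp_1(F)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:62} (1), $\Phi_S$ is a Schwartz function on $\AA^{m-1}$ whose values are cusp forms in $\sigma$. Summing their Fourier expansions, we get
\[\Lambda_S(\Phi)=\sum_{x\in F^{m-1}}\sum_{t\in F^\times}c_t\bigl(\Phi_S(x)(t)\bigr)=\sum_{x\in F^{m-1}}\mathrm{ev}(\Phi_S(x)),\]
where $\mathrm{ev}$ is evaluation at the identity of $G_1(\AA)$. Summation over $x$ is invariant under $\omega_S(\Sp_1(F))$ by Weil's theorem, and $\mathrm{ev}$ is invariant under $\sigma^{\det S}(\Sp_1(F))$. Now apply (\ref{32}).
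\end{proof}

The matrices with singular upper left block are not covered by this lemma, and we remove them at an auxiliary place. Choose two places $v_1,v_2\notin\Sigma$. For $i=1,2$, choose a locally constant section $\Phi^i$ over $F_{v_i}$ whose support is compact, meets every $\GL_m(F_{v_i})$-orbit in $\Sym_m^\times$, and consists of nonsingular matrices with nonsingular upper left block. It is a smooth vector by the proof of Proposition \ref{prop:61}. Choose $k\geq1$ such that it is fixed by the principal congruence subgroup $K_i(k)$ of level $\fp_{v_i}^k$. Put
\[\Pi^{(i)}=\Phi^i\otimes\bigotimes_{v\neq v_i}\Pi_m(\sigma_v)^\infty,\qquad H_i=K_i(3k)\,G_m(\AA^{v_i}).\]

\begin{lemma}\label{lem:73}
The restriction of $\Lambda$ to $\Pi^{(i)}$ is invariant under $\Sp_m(F)\cap H_i$.
\end{lemma}

\begin{proof}
All congruences are taken at $v_i$. The elements of $\Sp_m(F)$ congruent to $1$ modulo $\fp^k$ preserve $\Pi^{(i)}$. Let $\Gamma$ be the subgroup of those which preserve the restriction of $\Lambda$. On $\Pi^{(i)}$ we have $\Lambda=\sum_S\Lambda_S$. By Lemmas \ref{lem:71} and \ref{lem:72}, $\Gamma$ contains all elements of $P_m(F)$ and of $\Sp_1(F)$ congruent to $1$ modulo $\fp^k$.

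Let $\varepsilon$ be the last basis vector of $F^m$, and take $\varpi\in F$. By conjugation, $\Gamma$ contains $\trs\bn(ay\trs y)$ for all rational $a\equiv0$ and $y\equiv\varepsilon$ modulo $\fp^k$. For an integral vector $x$ and $y_\pm=\varepsilon\pm\varpi^kx$, we have
\[y_+\trs y_++y_-\trs y_--2\varepsilon\trs\varepsilon=2\varpi^{2k}x\trs x.\]
Hence $\Gamma$ contains $\trs\bn(b)$ for every rational $b\equiv0\pmod{\fp^{3k}}$. Every element of $\Sp_m(F)\cap H_i$ is the product of such a matrix and an element of $P_m(F)\cap H_i$.
\end{proof}

By weak approximation, $G_m(\AA)=\Sp_m(F)(H_1\cap H_2)$. For $\Phi\in\Pi^{(i)}$ we can therefore define a left $\Sp_m(F)$-invariant function by
\[\cF^i_\Phi(\delta g)=\Lambda(g\Phi)\qquad(\delta\in\Sp_m(F),\ g\in H_i).\]
The map $\cF^i$ is $G_m(\AA^{v_i})$-equivariant, and $\cF^1=\cF^2$ on $\Pi^{(1)}\cap\Pi^{(2)}$.

\begin{proposition}\label{prop:74}
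The map $\cF^1$ extends uniquely to a $G_m(\AA)$-equivariant map $\cF$ on $\Pi^\infty$. It is injective and satisfies Theorem \ref{thm:32} {\rm(1)}.
\end{proposition}

\begin{proof}
The representations at $v_1$ and $v_2$ are irreducible. So we must put
\[\cF_{D\Phi^1\otimes\Psi}=D\cF^1_{\Phi^1\otimes\Psi}\]
for $D$ in the group algebra of $G_m(F_{v_1})$, acting by right translation. To see that this is well defined, suppose that $D\Phi^1=0$. If $\Psi$ has component $\Phi^2$ at $v_2$, then
\[D\cF^1_{\Phi^1\otimes\Psi}=D\cF^2_{\Phi^1\otimes\Psi}=\cF^2_{D\Phi^1\otimes\Psi}=0.\]
The $\Psi$ for which the left-hand side vanishes form a $G_m(F_{v_2})$-stable subspace, which is therefore the whole space. Equivariance is now clear.

If $\Phi\in\Pi^{(1)}$, then $\cF_\Phi(\bn(b))=\Lambda(\bn(b)\Phi)$ for all adelic $b$, so the $B$-th coefficient of $\cF_\Phi$ is $W_B(\Phi)$. In general, the difference between these two linear forms is a multiple of $w_B$ in the variable at $v_1$. It thus vanishes if $\Phi^1(B)\neq0$. Every rational $B$ is $\GL_m(F)$-equivalent to such a matrix, and both forms transform in the same way under $\GL_m(F)$. This proves (1).

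Let $\Phi\neq0$. Enlarge $\Sigma$ for the moment so that $\Phi=\Phi_\Sigma\otimes\bigotimes_{v\notin\Sigma}\Phi_v^\circ$. Choose a $\GL_m(F_\Sigma)$-orbit $\cO$ on which $\Phi_\Sigma$ does not vanish. There is a nonzero form in $\sigma^\infty$ whose Kirillov function over $F_\Sigma$ is supported in the square class $\det\cO$. Hence $c_t\neq0$ for some $t\in F^\times\cap\det\cO$. By weak approximation, there is a rational $S$ such that $B=\diag[S,t/\det S]$ lies in $\cO$. At every other place some translate of $\Phi_v^\circ$ is nonzero at $B$, and for almost all places $\Phi_v^\circ$ itself is. So $W_B(g\Phi)\neq0$ for some $g$.
\end{proof}

We turn to Theorem \ref{thm:32} (2). By the continuity of $\Lambda$, the function $\cF_\Phi$ has uniform moderate growth. By Theorem \ref{thm:31} (2), it is finite under the centre of the enveloping algebra. So it is an automorphic form.

We apply Langlands' criterion \cite[I.4.11]{MW}. Consider the maximal parabolic subgroup with Levi factor $\GL_j\times\Sp_{m-j}$. Let a character of the centre of $\GL_j$, with absolute value $|\;|^\nu$, occur in the normalized constant term. It suffices to show that $\nu<0$. At every $v\notin\Sigma$, this character occurs in the Jacquet module of $I_m(\mu_v)$. By the geometric lemma, the $\GL_j$-parts of that module are induced, up to $\gamma^m$, from the characters
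\[\mu_v|\det|^{-(m-j_1)/2}\otimes\mu_v^{-1}|\det|^{-(m-j_2)/2}\]
of $\GL_{j_1}\times\GL_{j_2}$, where $j_1+j_2=j$. Thus
\[\nu=j_1\Bigl(e_v-\frac{m-j_1}2\Bigr)+j_2\Bigl(-e_v-\frac{m-j_2}2\Bigr).\]
This is negative unless $j_1=m$ or $j_2=m$. If $\nu\geq0$, then $j=m$, and an irreducible subquotient of this part of the constant term is one-dimensional at every $v\notin\Sigma$. It is then given by a Hecke character whose component at each such $v$ is $\mu_v^{\pm1}$. By the theorem of Jacquet and Shalika \cite{JS}, this contradicts the cuspidality of $\pi$. This proves (2).

Finally we prove (3). Suppose that only anisotropic $B$ contribute on $\Pi'^\infty$. Their upper left blocks are nonsingular, so $\Lambda=\sum_S\Lambda_S$ on $\Pi'^\infty$. There $\Lambda$ is invariant under $P_m(F)$ and $\Sp_1(F)$, hence under $\Sp_m(F)$. The equality $\cF_\Phi(g)=\Lambda(g\Phi)$ holds on $\Pi'^\infty\cap\Pi^{(1)}$, which generates $\Pi'^\infty$. A nonsingular $B$ defines a nontrivial character of the group $\{\bn(z,y,0)\}\subset U_r$ for each $r<m$. Hence all constant terms vanish.

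Conversely, suppose that the image is cuspidal and that $B$ is isotropic. We may assume that $B$ begins with the orthogonal summand $\mtrx0110$. Put $A_a=\diag[a,a^{-1},1_{m-2}]$ for an idele $a$. Then $|W_B(\tilde A_a\Phi)|=|W_B(\Phi)|$ by (\ref{31}). As $|a|\to\infty$, the points $\bn(b)\tilde A_a$ leave every compact subset of $\Sp_m(F)\backslash G_m(\AA)$, uniformly in $b$, since they multiply the $(m+1)$-th basis row by $a^{-1}$. Cusp forms tend to zero at infinity, so $W_B(\Phi)=0$. The proof of Theorem \ref{thm:32} is complete.

\section{\bf Application to Maass wave forms}\label{sec:8}

Let $F=\QQ$, and let $\psi$ be the standard character. Let $u$ be an even Hecke-Maass cusp form on $\SL_2(\ZZ)$ with Laplace eigenvalue $\frac14+r^2$, where $r$ is real, and with Satake parameters $\alpha_p^{\pm1}$. Write $\alpha_p=p^{-s_p}$ and $s_\infty=ir$. Since the root number of $u$ is $1$, the representation $\sigma=\otimes I_1(|\;|_v^{s_v})$ is cuspidal automorphic \cite{W2}. It contains the forms of weight $\frac12$ corresponding to $u$.

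For $t\in\QQ^\times$, let $\psi_t$ be the primitive Dirichlet character of $\QQ(\sqrt t)$. Put $\lambda_\infty(t)=1$ and
\[\lambda_p(t)=(1-\psi_t(p)p^{-1/2}\alpha_p)/(1-p^{-1}\alpha_p^2).\]
By (\ref{22}), there is a function $C$ on $\QQ^\times/\QQ^{\times2}$ such that
\begin{equation}\label{81}
c_t(\otimes f_v(t))=C(t)\prod_v\lambda_v(t)|t|_v^{-s_v/2}w_t(f_v).
\end{equation}
For a fundamental discriminant $\fd$, including $1$, put $c(\fd)=C(\fd)\prod_p|\fd|_p^{-s_p/2}$. Take $f_p$ spherical for odd $p$, and take $f_2$ with $w_\fd(f_2)=\lambda_2(\fd)^{-1}$ for all $\fd$. Then $c(\fd)$ is the $\fd$-th Fourier coefficient of $\otimes f_v$, relative to the Whittaker function $|\fd|^{-ir/2}w_\fd$.

Let $T$ be a nonsingular half-integral symmetric matrix of size $2n$ and any signature. Write $D_T=(-1)^n\det(2T)=\fd_T\ff_T^2$, with $\fd_T$ fundamental. By \cite{Ki}, the Siegel series of $T$ is given, with $X=p^{-s}$, by
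\begin{equation}\label{82}
b_p(T,s)=\frac{(1-X)\prod_{j=1}^n(1-p^{2j}X^2)}{1-\psi_{D_T}(p)p^nX}\,F_p(T;X),
\end{equation}
where $F_p$ is a polynomial. Put $\tilde F_p(T;X)=X^{-\ord_p\ff_T}F_p(T;p^{-n-1/2}X)$. With $\rho=\frac{ir}2+\frac{2n+1}4$, put
\[\Xi(Y,T)=(\det Y)^\rho\int_{\Sym_{2n}(\RR)}|\det(X+iY)|^{-2\rho}e^{-2\pi i\tr(TX)}dX.\]
This $L^2$ Fourier transform is a confluent hypergeometric function in the sense of \cite{Sh1}.

\begin{theorem}\label{thm:81}
For every $n\geq1$, there is a nonzero square-integrable eigenform $\cF$ of weight zero on $\Sp_{2n}(\ZZ)$ with standard $L$-function
\[\zeta(s)\prod_{j=1}^{2n}L\bigl(s+n+\tfrac12-j,u\bigr),\]
such that the nonsingular part of the Fourier expansion of $\cF(X+iY)$ is
\[\sum_{\det T\neq0}c(\fd_T)|D_T|^{-ir/2}\prod_p\tilde F_p(T;\alpha_p)\,\Xi(Y,T)\,e^{2\pi i\tr(TX)}.\]
It is a cusp form if and only if $n=1$ and $c(1)=0$.
\end{theorem}

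\begin{proof}
We apply Theorem \ref{thm:32} to $\sigma^{(-1)^n}$ with $m=2n$. Since $\gamma^{2n}=\chi_{-1}^n$, the local component $I_{2n}(\chi_{-1}^n|\;|^{s_v})$ is the representation of $\Sp_{2n}(\QQ_v)$ induced from $|\det|^{s_v}$. This gives the $L$-function. Let $f_v$ be its spherical vector. Then $w_T(f_p)=b_p(T,s_p+n+\frac12)$, and the translates of $f_\infty$ give $\Xi(Y,T)e^{2\pi i\tr(TX)}$, up to the normalization of measures.

By (\ref{82}), we have
\[\lambda_p(D_T)|D_T|_p^{-s_p/2}w_T(f_p)=\kappa_p|\fd_T|_p^{-s_p/2}\tilde F_p(T;\alpha_p),\]
where $\kappa_p\neq0$ is independent of $T$. For odd $p$ it is the constant $\kappa$ in the proof of Lemma \ref{lem:62}. The expansion now follows from (\ref{81}) and Theorem \ref{thm:32} (1).

The representation $\Pi$ is irreducible by Theorem \ref{thm:31} (2), as we may change the entries of a diagonal matrix one at a time. A binary form is isotropic exactly when $\fd_T=1$, whereas isotropic forms of larger rank exist with every determinant. The last assertion follows from Theorem \ref{thm:32} (3).
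\end{proof}

Cusp forms arise from the following local conditions.

\begin{corollary}\label{cor:82}
Let $F$ and $\sigma$ be as in Theorem \ref{thm:32}. Suppose that one of the following holds at some place $v$:
\begin{enumerate}
\item[(i)] $v$ is real and $\sigma_v$ is a holomorphic discrete series representation;
\item[(ii)] $v$ is finite, $\sigma_v$ is the odd part of $\omega_1$, and $m\in\{3,4\}$.
\end{enumerate}
Then the series $\sum_BW_B(g\Phi)$, where $\Phi$ runs over the smooth vectors supported at $v$ on positive definite matrices in case {\rm(i)} and on anisotropic matrices in case {\rm(ii)}, form a nonzero cuspidal representation of $G_m(\AA)$.
\end{corollary}

\begin{proof}
In both cases $\cL_t(\sigma_v)\neq0$ exactly when $t$ is a square. By Theorem \ref{thm:31} (2), each orbit of square determinant supports a subrepresentation. The matrices in the statement contain such an orbit, and its elements are anisotropic. Theorem \ref{thm:32} (3) applies.
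\end{proof}

Condition (ii) holds, after $\sigma$ is replaced by some $\sigma^d$, for the representation attached to any odd Maass newform of prime level $p$ and trivial character. Indeed, $\prod_v\tau_v(-1)=1$ forces $\tau_p(-1)=-1$. This singles out the odd Weil representation in the local Waldspurger packet at $p$ \cite{W2}.

\begin{thebibliography}{GHP}
\bibitem[A]{A} J.~Arthur, \emph{The endoscopic classification of representations}, Amer. Math. Soc., 2013.
\bibitem[CP]{CP} J.~Cogdell and I.~Piatetski-Shapiro, Converse theorems for $\GL_n$, Publ. Math. IH\'ES 79 (1994).
\bibitem[DI]{DI} W.~Duke and \"O.~Imamo\={g}lu, A converse theorem and the Saito-Kurokawa lift, Int. Math. Res. Not. (1996).
\bibitem[GI]{GI} W.~T.~Gan and A.~Ichino, Formal degrees and local theta correspondence, Invent. Math. 195 (2014).
\bibitem[GHP]{GHP} S.~Gelbart, R.~Howe and I.~Piatetski-Shapiro, Uniqueness and existence of Whittaker models for the metaplectic group, Israel J. Math. 34 (1979).
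\bibitem[GJ]{GJ} S.~Gelbart and H.~Jacquet, A relation between automorphic representations of $\GL(2)$ and $\GL(3)$, Ann. Sci. \'Ec. Norm. Sup\'er. 11 (1978).
\bibitem[GRS]{GRS} D.~Ginzburg, S.~Rallis and D.~Soudry, Construction of CAP representations for symplectic groups using the descent method, in \emph{Automorphic representations, $L$-functions and applications}, de Gruyter, 2005.
\bibitem[I1]{Ik1} T.~Ikeda, On the theory of Jacobi forms and Fourier-Jacobi coefficients of Eisenstein series, J. Math. Kyoto Univ. 34 (1994).
\bibitem[I2]{Ik2} T.~Ikeda, On the lifting of elliptic cusp forms to Siegel cusp forms of degree $2n$, Ann. of Math. 154 (2001).
\bibitem[IY]{IY} T.~Ikeda and S.~Yamana, On the lifting of Hilbert cusp forms to Hilbert-Siegel cusp forms, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[JS]{JS} H.~Jacquet and J.~Shalika, On Euler products and the classification of automorphic forms II, Amer. J. Math. 103 (1981).
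\bibitem[JL]{JL} D.~Jiang and B.~Liu, On cuspidality of global Arthur packets for symplectic groups, preprint, 2016.
\bibitem[JLZ]{JLZ} D.~Jiang, B.~Liu and L.~Zhang, Poles of certain residual Eisenstein series of classical groups, Pacific J. Math. 264 (2013).
\bibitem[Ka]{Ka} M.~Karel, Functional equations of Whittaker functions on $p$-adic groups, Amer. J. Math. 101 (1979).
\bibitem[KS]{KS} D.~Kazhdan and G.~Savin, The smallest representation of simply laced groups, Israel Math. Conf. Proc. 2 (1990).
\bibitem[Ki]{Ki} Y.~Kitaoka, Dirichlet series in the theory of Siegel modular forms, Nagoya Math. J. 95 (1984).
\bibitem[KR]{KR} S.~Kudla and S.~Rallis, Ramified degenerate principal series representations for $\Sp(n)$, Israel J. Math. 78 (1992).
\bibitem[L]{L} J.-S.~Li, Singular unitary representations of classical groups, Invent. Math. 97 (1989).
\bibitem[LW]{LW} W.-W.~Li, Arthur packets of metaplectic groups, preprint, 2024.
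\bibitem[MW]{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem[PS]{PS} I.~Piatetski-Shapiro, On the Saito-Kurokawa lifting, Invent. Math. 71 (1983).
\bibitem[Po]{Po} N.~S.~Poulsen, On $C^\infty$-vectors and intertwining bilinear forms for representations of Lie groups, J. Funct. Anal. 9 (1972).
\bibitem[Se]{Se} J.-P.~Serre, \emph{Trees}, Springer, 1980.
\bibitem[S1]{Sh1} G.~Shimura, Confluent hypergeometric functions on tube domains, Math. Ann. 260 (1982).
\bibitem[S2]{Sh2} G.~Shimura, \emph{Arithmeticity in the theory of automorphic forms}, Amer. Math. Soc., 2000.
\bibitem[T]{T} P.~Torasso, M\'ethode des orbites de Kirillov-Duflo et repr\'esentations minimales des groupes simples sur un corps local de caract\'eristique nulle, Duke Math. J. 90 (1997).
\bibitem[W1]{W1} J.-L.~Waldspurger, Correspondance de Shimura, J. Math. Pures Appl. 59 (1980).
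\bibitem[W2]{W2} J.-L.~Waldspurger, Correspondances de Shimura et quaternions, Forum Math. 3 (1991).
\bibitem[Y]{Y} S.~Yamana, Jacobi forms of degree one, arXiv preprint, 2008.
\end{thebibliography}
\end{document}
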